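\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\sech}{sech}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dk}{\mathsf k}
\newcommand{\dn}{\mathsf j}

\begin{document}

\title{The Long Fading of the Wobbling Kink}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The wobbling of the $\phi^4$ kink fades as its second harmonic is radiated away.
The method of multiple scales describes this process by a cubic amplitude equation, on times of order $\epsilon^{-2}$, where $\epsilon$ is the initial amplitude.
The known rigorous decay rates stop short of $\epsilon^{-4}$, the time at which the emitted waves become nonlinear.
We prove that for odd localised perturbations of the kink, the amplitude equation gives the modulus and the phase of the wobbling, with a small relative error, up to times of order $\epsilon^{-6}$.
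The radiation is controlled by a higher-spin current that the $\phi^4$ equation conserves up to terms of the fifth degree.
This control suffices to show that the waves returning to the kink have little effect on its mode.
\end{abstract}

\section{Prologue}

Before simulating a wobbling kink, one usually lines the ends of the computational interval with absorbers.
The kink rings, the waves run off to the left and right, and nothing comes back.
A theorist achieves the same with a stroke of the pen, by keeping only the outgoing solution.

The infinite line has no absorbers.
The waves emitted at the start are still there when the wobbling has almost died out.
They carry much more energy than is left in the mode, and they interact with each other.
A faint echo from them could upset the decay. This paper is about how long the kink can be guaranteed not to hear one.

\section{Fading mode}

The $\phi^4$ equation,
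\begin{equation}\label{phi4}
\tfrac12\phi_{tt}-\tfrac12\phi_{xx}-\phi+\phi^3=0,
\end{equation}
has the kink solution $H=\tanh x$. Its perturbation $u=\phi-H$ satisfies
\begin{equation}\label{ueq}
u_{tt}+Lu+N(u)=0,\qquad L=-\partial_x^2+4-6\sech^2x,\qquad N(u)=6Hu^2+2u^3 .
\end{equation}
We write $\ip{f}{h}=\int_{-\infty}^\infty fh$, with no complex conjugation, and $\|\cdot\|$ for the $L^2$ norm.
On odd functions, the spectrum of $L$ consists of the half-line $[4,\infty)$ and the eigenvalue $\omega_0^2=3$.
The eigenfunction is the wobbling mode $Y=\sech x\tanh x$, with $\|Y\|^2=2/3$. Its complex amplitude is
\begin{equation}\label{adef}
a(t)=\tfrac34\, e^{-i\omega_0t}\,\ip{Y}{u-iu_t/\omega_0}.
\end{equation}

The oscillating kink was observed by Getmanov \cite{Get} and expanded in powers of its amplitude by Segur \cite{Seg}.
The $t^{-1/2}$ decay law is due to Malomed \cite{Mal} and to Manton and Merabet \cite{MM}.
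Barashenkov and Oxtoby \cite{BO,B} constructed a multiscale expansion whose central outcome, for a kink at rest, is the equation
\begin{equation}\label{amp}
A_t=\tfrac{i}{2}\,\omega_0\zeta\,|A|^2A,\qquad \zeta=3\ip{Y^2}{Y^2}+\ip{g}{2f_0+f_1}.
\end{equation}
Here $g=6HY^2$, and $f_0=(H-\frac32x)\sech^2x$ solves $Lf_0=-g$.
The function $f_1$ is the odd solution of $(L-12)f_1=-g$ that has the outgoing form $\mathcal Je^{-ik_0x}+O(e^{-2x})$ as $x\to\infty$, with $k_0=\sqrt8$ and a constant $\mathcal J$.
The imaginary part of $\zeta$ is positive \cite{BO}:
\[
\zeta_I=3\pi^2k_0/\sinh^2(\pi k_0/2).
\]
The solution of (\ref{amp}) that starts at $a(0)$ is
\begin{equation}\label{A}
A(t)=a(0)\left(1+\omega_0\zeta_I|a(0)|^2t\right)^{i\zeta/(2\zeta_I)} .
\end{equation}
The derivation in \cite{BO,B} is formal, and covers times up to $t\sim\epsilon^{-2}$, where $\epsilon\sim|a(0)|$.

The rigorous theory of radiation damping goes back to Sigal \cite{Sig} and to Soffer and Weinstein \cite{SW}.
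Kowalczyk, Martel and Mu\~noz \cite{KMM} proved that small odd perturbations of the $\phi^4$ kink tend to zero locally, and that $\int|a|^4dt$ is finite.
Their virial method has since been extended to other kinks \cite{KM,CM,CLY}, but it gives no pointwise rate of decay.
Rates valid for all times were obtained by Kopylova and Komech \cite{KK} and, recently, by Chen, Diebou, Kairzhan and Pusateri \cite{CDKP}.
Both works require the quadratic and cubic terms to vanish far from the kink, which excludes (\ref{phi4}).

For the $\phi^4$ model itself, the strongest result known to us is that of Delort and Masmoudi \cite{DM}.
For odd, smooth and localised data they proved the bound $|a|\le C\epsilon(1+\epsilon^2t)^{-1/2}$, along with dispersive estimates of the radiation, for $t\le\epsilon^{-4+c}$ with any $c>0$.

The exponent $4$ has a physical meaning.
Most of the energy leaves the kink in two wave trains of amplitude $\epsilon^2$ and length $\epsilon^{-2}$.
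At $t\sim\epsilon^{-4}$, dispersion and the cubic self-action reshape these trains together, and the radiation stops being nearly linear.
We will show that the amplitude equation survives this stage.

\medskip\noindent
{\bf Theorem.}
{\it Let $u_0$ and $u_1$ be real odd Schwartz functions, not both orthogonal to $Y$.
There are positive constants $\epsilon_0$, $c$ and $C$ such that, for $0<\epsilon<\epsilon_0$, the solution of (\ref{phi4}) with $\phi(x,0)=\tanh x+\epsilon u_0$ and $\phi_t(x,0)=\epsilon u_1$ satisfies}
\begin{equation}\label{main}
\left|\frac{a(t)}{A(t)}-1\right|\le C\,(\epsilon+\epsilon^6t)^{1/4},\qquad 0\le t\le c\,\epsilon^{-6}.
\end{equation}

The initial condition used in \cite{BO,B} is the case $u_0=2Y$, $u_1=0$.

Several of our tools are borrowed.
Hyperbolic coordinates were brought to the Klein--Gordon equation by Klainerman \cite{Kl}; see \cite{LS} for the one-dimensional case.
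The combination of a virial identity with a double Darboux transformation comes from \cite{KM}.
The absence of three-wave resonances is the basis of Shatah's normal form \cite{Sh}.
Our main estimate is a relativistic counterpart of the pseudoconformal law for the nonlinear Schr\"odinger equation \cite{GV}.
The new step is to build this estimate, and the virial one, on an approximate conservation law modelled on that of the Bullough--Dodd equation \cite{DB,ZS}.

The paper is organised as follows.
Section \ref{proper} introduces the coordinates and three bounds that are to be propagated in time.
Section \ref{remnant} derives the approximate conservation law.
In sections \ref{near} and \ref{far} we apply it to the radiation near the kink and far from it.
Section \ref{echo} justifies the outgoing-wave condition, and section \ref{amplitude} completes the proof.
Section \ref{remarks} sums up.

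\section{Proper time and the expanding frame}\label{proper}

We reset the clock so that the data are given at $t_0=\epsilon^{-2}$. This multiplies $a$ by a constant phase factor.
The solution is smooth, odd and global, and the conservation of energy keeps $\phi$ bounded.
For $t_0\le t\le t_0+1$, the function $u$ and its derivatives are $O(\epsilon)$ in the Schwartz class.

A quantity will be called {\it negligible\/} if it is smaller than every power of $\epsilon$.
The energy in the region $|x|>t-t_0+\epsilon^{-1}$ is negligible initially and cannot grow.
Applying the energy inequality in this region to the successive derivatives of (\ref{phi4}), we lose at most a factor $Ct$ per derivative.
So $u$ and its derivatives are negligible there for $t\le\epsilon^{-11}$.
We may therefore multiply $u$ by a smooth cutoff in $|x|-t$ and assume that it is supported in
\begin{equation}\label{supp}
|x|\le t-t_0+\epsilon^{-1}+1.
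\end{equation}
This adds negligible terms to (\ref{ueq}) and (\ref{adef}), which we omit from the formulas.

Let $\tau$ be the proper time and $s$ the arc length along the hyperbola $\tau=\mathrm{const}$:
\[
t=\tau\cosh(s/\tau),\qquad x=\tau\sinh(s/\tau),\qquad dt\,dx=d\tau\,ds .
\]
In the region (\ref{supp}) we have $\tau^2\ge t_0t/2$, so the hyperbolas with $\tau\le\epsilon^{-6}$ only involve $t\le2\epsilon^{-10}$.
The part of this region with $\tau\le t_0$ lies in $t\le t_0+1$.
Introducing
\[
\Lambda=s\partial_s+\tfrac12,\qquad \nabla=\partial_\tau+\Lambda/\tau,
\]
we have $\Box\equiv\partial_t^2-\partial_x^2=\nabla^2-\partial_s^2+1/(4\tau^2)$. Equation (\ref{ueq}) becomes
\begin{equation}\label{sys}
\nabla u=w,\qquad \nabla w=-Lu-N(u)+r .
\end{equation}
From here on, $H$, $Y$, $L$ and $N$ are written in the variable $s$, and norms refer to $ds$, unless stated otherwise.
The difference $H(x)-H(s)$ and its derivatives are $O(\tau^{-2}e^{-|s|})$.
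Hence $\|r\|_{H^2}\le C\tau^{-2}\|u\|_{H^2}$ for small $u$.

Let $\Pi$ be the orthogonal projector onto the complement of $Y$. We set $\eta=\Pi u$, $\nu=\Pi w$ and
\[
u=qY+\eta,\qquad w=pY+\nu,\qquad b=\tfrac12(q-ip/\omega_0).
\]
The perturbation is measured by three quantities:
\[
E=\|u\|_{H^1}^2+\|w\|^2,\qquad
K=\|\eta_s\|_{H^2}^2+\|\nu_s\|_{H^1}^2,\qquad
\ell^2=\|\rho\eta\|_{H^3}^2+\|\rho\nu\|_{H^2}^2,
\]
where $\rho=\sech(s/8)$.
A wave travelling with the velocity $x/t$ has a constant phase along the hyperbola.
Thus $K$ measures how far the radiation departs from free expansion, while $\ell$ measures the radiation near the kink.
Since $\eta$ and $\nu$ are odd,
\begin{equation}\label{hardy}
\eta^2+\nu^2\le|s|K,\qquad \ell^2\le CK .
\end{equation}

We argue by continuity. Assume that
\begin{equation}\label{boot}
C_0^{-1}\le\tau|b|^2\le C_0,\qquad \tau K\le C_1,\qquad E\le C_2\epsilon^2
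\end{equation}
for $t_0\le\tau\le\tau_*$, where $\tau_*\le t_0+c\epsilon^{-6}$.
At $\tau=t_0$ these inequalities hold strictly if the constants are large enough.
We will choose $C_0$, $C_1$, $C_2$, in this order, and then small $c$ and $\epsilon_0$, so that they remain strict up to $\tau_*$.
The constants implied by $O(\cdot)$ may depend on $C_0,C_1,C_2$ but not on $\epsilon$, $c$ or $\tau_*$.

By (\ref{boot}) and the inequality $\|f\|_\infty^2\le\|f\|\,\|f_s\|$, the functions $\eta,\eta_s,\eta_{ss},\nu,\nu_s$ are uniformly $O(\mu)$, where $\mu=(\epsilon^2/\tau)^{1/4}$.
Our small parameter will be $\delta=(\epsilon^6\tau)^{1/4}$. Note that
\begin{equation}\label{scales}
|b|+\ell=O(\tau^{-1/2}),\qquad \tau^{-1/2}\le\mu\le\epsilon\le\delta,\qquad \mu^3=\delta/\tau,\qquad \mu^2\epsilon^2=\delta^2/\tau .
\end{equation}

The amplitudes $a$ and $b$ are easy to compare.
Only $|x|\le\epsilon^{-1}$ matters in (\ref{adef}).
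There $t-\tau$ and $x-s$ are $O((1+s^2)/t)$, and $u_t-w=O((1+s^2)t^{-3/2})$.
The functions $u$, $w$ and their first derivatives are $O((1+|s|)t^{-1/2})$, by (\ref{sys})--(\ref{boot}) or, for $t\le t_0+1$, by the initial bounds. Consequently
\begin{equation}\label{ab}
a(t)e^{i\omega_0t}=b|_{\tau=t}+O(t^{-3/2}).
\end{equation}

An overdot will denote the derivative along the flow (\ref{sys}) with $\Lambda$ and $r$ deleted:
\[
\dot q=p,\qquad \dot p=-3q-\tfrac32\ip{Y}{N(u)},\qquad \dot\eta=\nu,\qquad \dot\nu=-L\eta-\Pi N(u).
\]
The true derivatives include additional {\it frame terms}. As $\ip{Y}{\Lambda Y}=0$, we have
\begin{equation}\label{frame}
\begin{gathered}
b_\tau=\dot b+O(\ell/\tau+\epsilon\tau^{-2}),\\
\eta_\tau=\dot\eta-\Lambda\eta/\tau+e_1,\qquad \nu_\tau=\dot\nu-\Lambda\nu/\tau+e_2+\Pi r .
\end{gathered}
\end{equation}
Here $\tau e_1=\frac32\ip{Y}{\Lambda\eta}Y-q\Lambda Y$, and $e_2$ is the same expression with $\nu,p$ in place of $\eta,q$.
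Both are combinations of $Y$ and $\Lambda Y$ with coefficients $O(\tau^{-3/2})$.

We close this section with two rules for monomials in $\eta$, $\nu$ and their $s$-derivatives.
The {\it degree\/} of a monomial is its number of factors.
The {\it order\/} of $\partial_s^j\eta$ is $j$, that of $\partial_s^j\nu$ is $j+1$, and orders add in products.
A factor with $j\ge1$ is called {\it differentiated}.
A smooth function is {\it localised\/} if it and all its derivatives are $O(e^{-\kappa|s|})$ for each $\kappa<1$.

{\it The localisation rule.}
If $h$ is localised and a monomial $\mathsf m$ has degree $d$ and order at most $6$, then $\int h\,\mathsf m\,ds=O(\ell^{\min(d,3)})$.
Indeed, integration by parts reduces the order of each factor to $3$ or less.
At most two factors then have order $3$, and we estimate these in $L^2$ with the weight $\rho$.
The others are bounded pointwise, both by $C\ell/\rho$ and by a constant.

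{\it The dilation rule.}
The terms $-\Lambda\eta/\tau$ and $-\Lambda\nu/\tau$ change a monomial at the rate $-(s\partial_s+\mathrm{const})\mathsf m/\tau$.
So they contribute $\tau^{-1}\int(sh'+\mathrm{const}\cdot h)\,\mathsf m\,ds$ to the derivative of $\int h\,\mathsf m\,ds$, on the line or on the half-line $s>0$.
For $\|\partial_s^j\eta\|^2$ and $\|\partial_s^j\nu\|^2$, the contribution is the quantity itself multiplied by $-2j/\tau$.

\section{A remnant of integrability}\label{remnant}

Far to the right of the kink, the dotted flow reduces to the equation for perturbations of the vacuum:
\begin{equation}\label{vac}
\dot\eta=\nu,\qquad \dot\nu=\eta_{ss}-f(\eta),\qquad f=4\eta+n(\eta),\qquad n=6\eta^2+2\eta^3 .
\end{equation}
We consider this equation first, and restore the kink at the end of the section.
Let $W=\int_0^\eta f$ and
\[
L_0=4-\partial_s^2,\qquad P_0=(L_0-4)(L_0-1),\qquad P_1=L_0(L_0-3).
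\]
The sign $\simeq$ will mean equality up to the $s$-derivative of a differential polynomial.

Define $\partial_\pm F=\dot F\pm F_s$ and $\eta_j=\partial_+^j\eta$. Explicitly,
\[
\eta_1=\nu+\eta_s,\qquad \eta_2=2\partial_s\eta_1-f,\qquad \eta_3=2\partial_s\eta_2-f'\eta_1 .
\]
Equation (\ref{vac}) gives $\partial_-\eta_1=-f$, $\partial_-\eta_2=-f'\eta_1$ and $\partial_-\eta_3=-f'\eta_2-f''\eta_1^2$. Consider
\[
\Sigma=\tfrac12\eta_3^2+\tfrac52\eta_2^3-\tfrac{15}2\eta_1^2\eta_2^2,\qquad
\Theta=\tfrac12f'\eta_2^2+f''\eta_1^2\eta_2-\tfrac14(15f'+12)\eta_1^4 .
\]
Using $f'''=12$, we find
\[
\partial_-\Sigma+\partial_+\Theta=\left(\tfrac52f''-\tfrac{15}2f'+15f\right)\eta_1\eta_2^2-\tfrac{15}4f''\eta_1^5 .
\]
The constant and linear terms in the bracket cancel, leaving
\begin{equation}\label{current}
\partial_-\Sigma+\partial_+\Theta=15\eta^2(3+2\eta)\eta_1\eta_2^2-45(1+\eta)\eta_1^5\equiv16\,Q .
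\end{equation}
The right-hand side has no terms of degree lower than five.

The sum of the energy and momentum densities, $\frac12\eta_1^2+W$, is conserved exactly. Therefore the density
\[
\varrho=\tfrac1{16}(\Sigma+\Theta)-\tfrac12\eta_1^2-W
\]
satisfies $\dot\varrho\simeq Q$. Its quadratic part is
\begin{align}
&\tfrac12(\nu_{ss}-\nu+\eta_{sss}-3\eta_s)^2+\tfrac12(\nu_s+\eta_{ss}-2\eta)^2-\tfrac12(\nu+\eta_s)^2-2\eta^2\nonumber\\
&\qquad\simeq\tfrac12\nu P_0\nu+\tfrac12\eta L_0P_0\eta+\nu P_1\eta_s . \label{quad}
\end{align}
The time derivative of (\ref{quad}) is $\simeq-nP_0\nu-nP_1\eta_s$.
By the reflection symmetry of (\ref{vac}), the relation $\dot\varrho\simeq Q$ splits into two, for terms with an even and an odd number of $s$-derivatives.

Let $\dn$ be the odd part of $\varrho$ without its quadratic terms, and $R_{\dn}$ the odd part of $Q$. Then
\begin{equation}\label{jid}
\dot{\dn}\simeq nP_1\eta_s+R_{\dn}.
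\end{equation}
Each monomial of $\dn$ and $R_{\dn}$ contains a differentiated factor.

The even part requires an adjustment, because we need {\it two\/} differentiated factors in its remainder.
The even part of $Q$ equals $Q_0(\eta,\nu)+Q_1(\eta,\nu)\eta_{ss}$ plus terms that already have two.
The polynomial $Q_0$ is odd in $\nu$, so it can be written as $\nu\,Q_*(\eta,e)$ with $e=\frac12\nu^2+W$ and a polynomial $Q_*$. Put
\[
\Phi=\int_0^\eta Q_*(\eta',e)\,d\eta' .
\]
As a polynomial in $\eta$ and $\nu$, this has monomials of degree at least $5$ and order at most $4$.
Since $\dot e=\nu\eta_{ss}$, we have $\dot\Phi=Q_0+\Phi_e\,\nu\eta_{ss}$.
Subtracting $\Phi$ from $\varrho$ thus removes $Q_0$.
The remaining term $(Q_1-\Phi_e\nu)\eta_{ss}$ acquires a second differentiated factor upon integration by parts.

Let $\dk$ be the even part of $\varrho-\Phi$ without its quadratic terms, with the terms $F(\eta,\nu)\eta_{ss}$ and $F(\eta,\nu)\nu_{ss}$ integrated by parts in the same way. Then
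\begin{equation}\label{kid}
\dot{\dk}\simeq nP_0\nu+R_{\dk},
\end{equation}
where each monomial of $R_{\dk}$ has at least two differentiated factors.
The cubic terms of $16\varrho$ that are free of $s$-derivatives add up to
\[
48\eta\nu^2-160\eta^3+192\eta^3-48\eta\nu^2-32\eta^3=0 .
\]
Hence each monomial of $\dk$ either has at least two differentiated factors, or has none and is of degree at least $4$.

The monomials of $\dk$ and $\dn$ have degree at least $3$, order at most $6$, and no factor of order above $3$.
Those of $R_{\dk}$ and $R_{\dn}$ have degree at least $5$ and no factor of order above $2$.
The operator $\partial_s$ preserves the degree and raises the order by one.
It follows that the fluxes hidden in (\ref{jid}) and (\ref{kid}) have degree at least $3$ and order at most $6$.

We now restore the kink. Fix a smooth $\chi(s)$, equal to $0$ for $s\le1$ and to $1$ for $s\ge2$.
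Estimating two factors in $L^2$ and the rest by $\mu$, and using (\ref{scales}), we obtain, monomial by monomial,
\begin{equation}\label{size}
\int\chi\dk\,ds=O(\mu K+\mu^2\epsilon^2)=O(\delta/\tau),\qquad \int\chi\dn\,ds=O(\epsilon\tau^{-1/2}).
\end{equation}
In the same way, $\int\chi R_{\dk}\,ds=O(\mu^3K)$ and $\int\chi R_{\dn}\,ds=O(\mu^3\epsilon K^{1/2})$.

Denote $S=N(u)-N(\eta)$, so that
\begin{equation}\label{S}
S=q^2g+12qHY\eta+2q^3Y^3+6q^2Y^2\eta+6qY\eta^2 .
\end{equation}
The actual $\dot\nu$ differs from that in (\ref{vac}) by
\[
6\eta\sech^2s+6(1-H)\eta^2-S+\tfrac32\ip{Y}{N(u)}Y .
\]
On $s\ge1$, each term here has a localised coefficient, and either contains $\eta$ or carries a factor $O(|b|^2+\ell^2)$.
By the localisation rule, these terms contribute $O(\ell^3+|b|^2\ell^2)$ to the derivatives of the integrals (\ref{size}).
So do the fluxes, which get multiplied by $\chi'$. We arrive at
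\begin{align}
\int\chi\dot{\dk}\,ds&=\int\chi\,nP_0\nu\,ds+O(\delta\tau^{-2}+\tau^{-1/2}\ell^2),\label{kdot}\\
\int\chi\dot{\dn}\,ds&=\int\chi\,nP_1\eta_s\,ds+O(\epsilon\tau^{-3/2}+\tau^{-1/2}\ell^2).\label{jdot}
\end{align}

\section{Radiation near the kink}\label{near}

The Darboux operator $\mathcal D=(\partial_s+H)(\partial_s+2H)=\partial_s^2+3H\partial_s+2$ preserves oddness and satisfies
\[
\mathcal DY=0,\qquad \mathcal DL=L_0\mathcal D,\qquad \mathcal D\mathcal D^*=P_1 .
\]
Its odd null vectors are the multiples of $Y$. Therefore any odd $\eta$ orthogonal to $Y$ can be recovered from $\mathcal D\eta$:
\begin{equation}\label{inv}
\eta=\mathcal D^*y,\qquad y=P_1^{-1}\mathcal D\eta .
\end{equation}
The functions $v_1=\mathcal D\eta$ and $v_2=\mathcal D\nu$ obey $\dot v_1=v_2$, $\dot v_2=-L_0v_1-\mathcal DN(u)$.
The kernel of $P_1^{-1}$ decays as $e^{-|s|}$, faster than $\rho$, and so (\ref{inv}) implies
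\begin{equation}\label{lv}
\ell^2\le C\left(\|\rho v_1\|_{H^1}^2+\|\rho v_2\|^2\right).
\end{equation}

Take $\psi=1-e^{-s/5}$ and a small constant $\varkappa>0$, and define
\[
\mathcal I=\int_0^\infty\left[v_2\left(\psi\,\partial_sv_1+\tfrac12\psi'v_1\right)-\varkappa\rho^2v_1v_2+\chi\dn\right]ds .
\]
Under the linear flow, the derivative of the first term is
\[
-\int_0^\infty\left[\psi'(\partial_sv_1)^2-\tfrac14\psi'''v_1^2\right]ds=-\tfrac15\int_0^\infty V_s^2\,ds,\qquad V=e^{-s/10}v_1 .
\]
There are no boundary terms, as $\psi(0)=v_1(0)=0$.
Since $V^2\le s\int_0^\infty V_s^2$ and $\rho^2\le4e^{-s/4}$, the last integral dominates $\|\rho v_1\|_{H^1}^2$.
The second term of $\mathcal I$ yields $-\frac12\varkappa\|\rho v_2\|^2$, plus at most $C\varkappa\|\rho v_1\|_{H^1}^2$.
In view of (\ref{lv}), for small $\varkappa$ the sum is at most $-c_1\ell^2$, with some $c_1>0$.

The nonlinearity adds
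\[
-\int_0^\infty\mathcal D\bigl(S+N(\eta)\bigr)\left(\psi\,\partial_sv_1+\tfrac12\psi'v_1-\varkappa\rho^2v_1\right)ds .
\]
The part with $S$ is $O(|b|^2\ell+|b|\ell^2)=O(\ell/\tau)$.
In the other part we replace $H$ by $1$, $\psi$ by $\chi$, and $\psi'$ and $\rho^2$ by $0$.
The error terms have degree at least $3$ and coefficients $O(e^{-s/5})$.
We estimate the factor of the highest order by $\ell$, which uses up the weight $e^{-s/8}$, and the other factors by $C(1+s)K^{1/2}$.
So the error is $O(\ell K)=O(\ell/\tau)$.

The replacement turns $\mathcal D$ into $\mathcal D_\infty=(\partial_s+1)(\partial_s+2)$, and $\mathcal D_\infty^*\mathcal D_\infty=P_1$.
What is left is therefore $-\int\chi\,nP_1\eta_s\,ds+O(\ell^3)$.
This integral is cancelled by the one in (\ref{jdot}).

Each monomial in the quadratic part of $\mathcal I$ has either a differentiated factor or an exponentially decaying coefficient.
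Together with (\ref{hardy}) and (\ref{size}), this gives $\mathcal I=O(\epsilon\tau^{-1/2})$, term by term.
By the dilation rule, the $\Lambda$-terms in (\ref{frame}) contribute $O(\epsilon\tau^{-3/2})$ to $d\mathcal I/d\tau$. So do $e_1$, $e_2$ and $r$. Altogether,
\[
\frac{d\mathcal I}{d\tau}\le-c_1\ell^2+O(\ell/\tau+\epsilon\tau^{-3/2})\le-\frac{c_1}2\ell^2+O(\epsilon\tau^{-3/2}).
\]
Integration gives the decay of the radiation near the kink:
\begin{equation}\label{local}
\int_T^{\tau_*}\ell^2\,d\tau=O(\epsilon T^{-1/2}),\qquad t_0\le T\le\tau_* .
\end{equation}

\section{Radiation in free expansion}\label{far}

To control $K$, we let $P=(L-4)(L-1)$ and consider the quadratic form
\[
K_2=\tfrac12\ip{\nu}{P\nu}+\tfrac12\ip{L\eta}{P\eta}.
\]
By (\ref{inv}), $\ip{L\eta}{P\eta}=\ip{y}{L_0P_0P_1y}$, which is equivalent to $\|y_s\|_{H^4}^2$.
The function $y$ is odd, and it enters $\eta_s$ undifferentiated only with a localised coefficient. Hence $\|\eta_s\|_{H^2}\le C\|y_s\|_{H^4}$.
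The same argument applies to $\nu$, with one derivative fewer. Thus $K\le C_*K_2$, where $C_*$ is an absolute constant.

The form $K_2$ is not conserved, since the mode keeps emitting: $\dot K_2=-\ip{P\nu}{S+N(\eta)}$.
The energy of the mode, including its interaction with the radiation, is
\[
\mathcal W=4|b|^2+\int\bigl[U(u)-U(\eta)\bigr]ds,\qquad U(u)=2Hu^3+\tfrac12u^4,
\]
and $\dot{\mathcal W}=\ip{\nu}{S}$.
The emission takes place at $L=12$, where $P=88$. As $P-88=(L-12)(L+7)$, equation (\ref{S}) gives
\begin{equation}\label{K88}
\dot K_2+88\dot{\mathcal W}=-\ip{P\nu}{N(\eta)}-q^2\ip{(L-12)\nu}{g_1}+O(|b|\ell^2+|b|^3\ell),
\end{equation}
with $g_1=(L+7)\Pi g$.
Owing to the factor $L-12$, the second term is a time derivative to the leading order.
It is removed by a functional similar to the one used in \cite{KMM}:
\[
J=q^2\ip{L\eta}{g_1}-(6q^2+2p^2)\ip{\eta}{g_1}+2qp\ip{\nu}{g_1}+\tfrac12q^4\ip{g}{g_1}.
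\]
Indeed, $\dot p+3q=O(|b|^2+\ell^2)$ and $\ip{\dot\nu+L\eta+q^2g}{g_1}=O(|b|^3+|b|\ell+\ell^2)$, whence
\[
\dot J=q^2\ip{(L-12)\nu}{g_1}+O(|b|^5+|b|^3\ell+|b|\ell^2).
\]

The first term in (\ref{K88}) has an even integrand.
By the localisation rule, it equals $-2\int\chi\,nP_0\nu\,ds+O(\ell^3)$, and this is removed by (\ref{kdot}).
Accordingly, we define
\[
\mathcal K=K_2+88\,\mathcal W+J+2\int\chi\dk\,ds .
\]
Using (\ref{scales}), (\ref{size}) and $|b|^3\ell\le|b|^5+|b|\ell^2$, we obtain
\begin{equation}\label{Kprop}
\mathcal K=K_2+352|b|^2+O(\delta/\tau),\qquad \dot{\mathcal K}=O(\delta\tau^{-2}+\tau^{-1/2}\ell^2).
\end{equation}

It remains to add the frame terms. Up to quadratic terms with localised coefficients,
\[
2K_2=\|\nu_{ss}\|^2+3\|\nu_s\|^2+\|\eta_{sss}\|^2+7\|\eta_{ss}\|^2+12\|\eta_s\|^2 .
\]
Every term here has at least one derivative, so the dilation contributes at most $-2K_2/\tau+O(\ell^2/\tau)$.
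This is the red shift caused by the expansion.
The dilation of the cubic and higher terms of $\mathcal K$ contributes $O(\delta\tau^{-2})$.
The other frame terms in (\ref{frame}) contribute $O(\tau^{-3/2}\ell+\tau^{-5/2}+\epsilon^2\tau^{-2})$.
All these errors fit into the one in (\ref{Kprop}). Hence
\[
\frac{d}{d\tau}\left(\tau^2\mathcal K\right)\le704\,\tau|b|^2+O(\delta+\tau^{3/2}\ell^2).
\]
Summing (\ref{local}) over dyadic intervals shows that the integral of $\tau^{3/2}\ell^2$ from $t_0$ to $\tau$ is $O(\epsilon\tau)$. Therefore
\begin{equation}\label{Kfin}
\tau K\le C_*\left(C_{\rm in}+704\,C_0\right)+O(\delta),
\end{equation}
where $C_{\rm in}$ depends only on $u_0$ and $u_1$.
We choose $C_1\ge2C_*(C_{\rm in}+704C_0)$. The second inequality in (\ref{boot}) is then strict for small $\delta$.

The third inequality is simpler.
The energy $\mathcal E=\frac12\|w\|^2+\frac12\ip{u}{Lu}+\int U(u)\,ds$ is equivalent to $E$, because $u$ is small and odd, and it satisfies $\dot{\mathcal E}=0$.
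The dilation leaves $\|u\|$ and $\|w\|$ unchanged, so
\[
|\mathcal E_\tau|\le C'(K+|b|^2)/\tau+O(\mu\epsilon^2/\tau+\epsilon^2\tau^{-2}).
\]
Integrating, we get $E\le C''(1+C_0+C_1)\epsilon^2+O(\epsilon^3)$.
Neither $C'$ nor $C''$ depends on $C_0,C_1,C_2$, and it suffices to take $C_2=2C''(1+C_0+C_1)$.

\section{The absence of an echo}\label{echo}

The radiation acts on the mode mainly through the overlap $\xi=\ip{g}{\eta}$.
In this section we show that the zeroth and second harmonics of $\xi$ have, on average, the values predicted by the outgoing-wave condition.

Let $\gamma=\frac32\ip{g}{Y}$, so that $\Pi g=g-\gamma Y$, and define
\[
F_0=f_0+\tfrac13\gamma Y,\qquad F_2=f_1-\tfrac19\gamma Y,\qquad \zeta_m=\ip{g}{F_m}\quad(m=0,2).
\]
These functions satisfy $(L-3m^2)F_m=-\Pi g$.
Fix an interval $I=[T,T']\subset[t_0,\tau_*]$ with $T'\le2T$, and set
\[
\lambda=\epsilon^{-1/3}T^{1/2},\qquad\text{so that}\quad \epsilon^{-1}\ll\lambda\ll T.
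\]
Let $\beta$ be any smooth function supported in $[T+2\lambda,T'-2\lambda]$, with $\beta^{(j)}=O(\lambda^{-j})$ for $j\ge0$.
Outside integrals, $\mu$ and $\delta$ will stand for their values at $T$.

\subsection{An incoming probe}

We test equation (\ref{ueq}), in the original coordinates and on $x>0$, against
\[
\Psi=\beta(t+x/c_0)\,e^{-im\omega_0t}F_m(x),\qquad c_0=k_0/(2\omega_0).
\]
For $m=2$ this is a wave packet that approaches the kink with the group velocity $c_0$.

Let $\Omega$ be the part of the region (\ref{supp}) where $x>0$ and $T+\lambda\le t+x/c_0\le T'$.
In $\Omega$ we have $t>t_0+1$, $t\asymp T$ and $t_0\le\tau\le T'$. Also, $\tau$ is bounded below by a multiple of $T^{1/2}/\epsilon$.
The edge of the region (\ref{supp}) meets $\Omega$ at $s>\epsilon^{-1}$, where $Y$ is negligible.
So we may cut off $qY$, and hence $\eta$, in the same way as $u$.

Both $u$ and $\Psi$ vanish at $x=0$. Green's identity gives
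\begin{equation}\label{green}
\iint_\Omega\left[u\,(\partial_t^2+L)\Psi+N(u)\Psi\right]dt\,dx=0,
\end{equation}
where
\[
(\partial_t^2+L)\Psi=e^{-im\omega_0t}\left[-\beta\,\Pi g-2\beta'\left(im\omega_0F_m+F_m'/c_0\right)+(1-c_0^{-2})\beta''F_m\right].
\]
By the choice of $c_0$, the coefficient of $\beta'$ is localised on $x\ge0$. So are $F_0$ and $F_2-\mathcal Je^{-ik_0x}$.

Consider the terms of (\ref{green}) that have a localised coefficient.
Only $s\le\epsilon^{-1}$ contributes to these. There $\tau\in I$, while $t-\tau$ and $x-s$ are $O((1+s^2)/T)$.
Replacing $t$ by $\tau$, $x$ by $s$, and the argument of $\beta$ by $\tau$, changes each coefficient by $O(\lambda^{-1}e^{-s/2})$.
Since $\int e^{-|s|/2}|u|\,ds=O(T^{-1/2})$, the resulting error is $O(T^{1/2}/\lambda)=O(\epsilon^{1/3})$.
The localised terms with $\beta'$ and $\beta''$ obey the same bound.
By (\ref{S}) and (\ref{local}), the localised terms of $N(u)\Psi$ other than $q^2g\Psi$ contribute
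\[
O\left(\int_I\left(\tau^{-3/2}+\tau^{-1/2}\ell\right)d\tau\right)=O(\epsilon).
\]
Thus (\ref{green}) reduces to
\begin{equation}\label{red}
\tfrac12\int\beta e^{-im\omega_0\tau}\left(\xi-\zeta_mq^2\right)d\tau=X_m+O(\epsilon^{1/3}).
\end{equation}
Here $X_0=0$, and the echo is represented by
\[
X_2=\mathcal J\iint_\Omega\left[(1-c_0^{-2})\beta''\tilde\eta+\beta\left(6\tilde\eta^2+2\tilde\eta^3\right)\right]e^{-i\varphi}dt\,dx,
\qquad \tilde\eta=\chi\eta,\quad \varphi=2\omega_0t+k_0x .
\]

\subsection{Mismatch of velocities}

The probe moves inwards and the radiation outwards. We exploit this by integrating by parts along the boost
\[
Z=t\partial_x+x\partial_t=\tau\partial_s .
\]
Let $\|\cdot\|_\Omega$ be the $L^2$ norm over $\Omega$. From (\ref{boot}) and (\ref{scales}),
\begin{equation}\label{st1}
\|\tilde\eta\|_\Omega=O(\epsilon T^{1/2}),\qquad \|Z\tilde\eta\|_\Omega=O(T),\qquad \|\tilde\eta^2\|_\Omega=O(\delta).
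\end{equation}
In $\Omega$ we have $Z\varphi=k_0t+2\omega_0x\asymp T$. Put
\[
\sigma=\sigma_0+\sigma_1,\qquad \sigma_0=i\beta/(Z\varphi),\qquad \sigma_1=-i(Z\sigma_0)/(Z\varphi).
\]
The $j$th derivatives of $\sigma$ in $t$ and $x$ are $O(T^{-1}\lambda^{-j})$, and
$Z(\sigma e^{-i\varphi})=(\beta+Z\sigma_1)e^{-i\varphi}$ with $Z\sigma_1=O(\lambda^{-2})$.
So, if $G$ is a power of $\tilde\eta$,
\begin{equation}\label{ibp}
\iint_\Omega\beta Ge^{-i\varphi}=-\iint_\Omega\sigma\,(ZG)\,e^{-i\varphi}+O\left(\lambda^{-2}\iint_\Omega|G|\right).
\end{equation}

For the linear term of $X_2$ we use (\ref{ibp}) with $\lambda^2\beta''$ in place of $\beta$.
As the area of $\Omega$ is $O(T^2)$, this term is $O(T/\lambda^2)=O(\epsilon^{2/3})$.
For the nonlinear terms, the remainder in (\ref{ibp}) is $O(\epsilon^2T/\lambda^2)=O(\epsilon^2)$.
The main part of the cubic term is $O(T^{-1}\|\tilde\eta^2\|_\Omega\|Z\tilde\eta\|_\Omega)=O(\delta)$.
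This leaves the quadratic integral $\iint\sigma\tilde\eta\,(Z\tilde\eta)e^{-i\varphi}$.

\subsection{Mismatch of frequencies}

Two free waves cannot combine to form a third. In quantitative terms,
\begin{equation}\label{nonres}
4\left|\iint G_1G_2\,e^{-i\varphi}\right|\le\|(\Box+4)G_1\|\,\|G_2\|+\|G_1\|\,\|(\Box+4)G_2\|
\end{equation}
for smooth compactly supported $G_1$ and $G_2$, with the norms taken over the $(t,x)$ plane.
To see this, note that $4\omega_0^2-k_0^2=4$, so a Lorentz transformation takes $\varphi$ to $2t$.
The integral then pairs the Fourier components $(1+\omega,k)$ and $(1-\omega,-k)$, at which $\Box+4$ has the symbols $d_\pm=4+k^2-(1\pm\omega)^2$.
If $|\omega|\ge1$, then $|d_+-d_-|\ge4$. If $|\omega|\le1$, then $d_++d_-\ge4$.
In either case $|d_+|+|d_-|\ge4$, and (\ref{nonres}) follows from Plancherel's theorem and the Cauchy--Schwarz inequality.

We take $G_1=T\sigma\tilde\eta$ and $G_2=T^{-1}\beta_1Z\tilde\eta$.
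Here $\beta_1(t+x/c_0)$ is a cutoff on the scale $\lambda$, equal to $1$ on the support of $\beta$ and supported in $[T+\lambda,T'-\lambda]$.
By (\ref{st1}), $\|G_1\|=O(\epsilon T^{1/2})$ and $\|G_2\|=O(1)$.

Equations (\ref{frame}) give
\[
(\Box+4)\tilde\eta=-\chi\,n(\eta)+e_3,\qquad \|e_3\|_{H^1}=O(\ell+1/\tau)
\]
on each hyperbola.
The function $e_3$ collects the localised forces, the commutators with $\chi$, and the terms $\nabla e_1$, $e_2$, $\Pi r$ and $\eta/(4\tau^2)$.
Since $Z$ commutes with $\Box$, we infer from (\ref{local}) that $\|(\Box+4)\tilde\eta\|_\Omega=O(\delta)$ and
\[
\|(\Box+4)Z\tilde\eta\|_\Omega^2=O\left(\int_{t_0}^{T'}\tau^2\left(\mu^2K+\ell^2+\tau^{-2}\right)d\tau\right)=O(\mu^2T^2).
\]

The commutators of $\Box$ with $T\sigma$ and $\beta_1$ involve first derivatives multiplied by $O(\lambda^{-1})$, and undifferentiated terms multiplied by $O(\lambda^{-2})$.
In $\Omega$, any function $G$ satisfies
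\[
|G_t|+|G_x|\le C\,(T/\tau)\left(|\nabla G|+|G_s|+|G|/\tau\right).
\]
Using the lower bound on $\tau$ and the identity $\nabla Z=Z\nabla$, we find
\[
\|\partial_{t,x}\tilde\eta\|_\Omega^2=O(\epsilon^3T^{3/2})=O(\delta^2T),\qquad
\|\partial_{t,x}Z\tilde\eta\|_\Omega^2=O(T^2|\ln\epsilon|).
\]
Now $T^{1/2}\le\lambda$ and $\lambda^{-1}|\ln\epsilon|^{1/2}\le\mu$. Hence $\|(\Box+4)G_1\|=O(\delta)$ and $\|(\Box+4)G_2\|=O(\mu)$.
As $\epsilon T^{1/2}\mu=\delta$, the right-hand side of (\ref{nonres}) is $O(\delta)$.

All terms of $X_2$ have now been estimated, and (\ref{red}) becomes
\begin{equation}\label{out}
\int\beta\,e^{-im\omega_0\tau}\left(\xi-\zeta_mq^2\right)d\tau=O(\epsilon^{1/3}+\delta),\qquad m=0,2 .
\end{equation}
This is the outgoing-wave condition, deduced from the initial-value problem.

\section{The wobbling amplitude}\label{amplitude}

According to (\ref{frame}) and (\ref{S}), the mode obeys
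\[
b_\tau=i\omega_0b+\frac{i}{2\omega_0}\left(\gamma q^2+\gamma_3q^3\right)+\frac{i\omega_0}2\,q\,\xi+O(\tau^{-2}+\ell^2),
\]
where $q=b+\bar b$ and $\gamma_3=3\ip{Y^2}{Y^2}$.
Without the last two terms, this is the anharmonic oscillator $q''+3q+\gamma q^2+\gamma_3q^3=0$.
A polynomial change of variable $B=b+O(|b|^2)$ brings that oscillator to the normal form
\[
B'=i\omega_0B+\tfrac i2\omega_0\zeta_*|B|^2B+O(|B|^4),\qquad \zeta_*=\gamma_3-\tfrac{10}{27}\gamma^2 .
\]
(The value of $\zeta_*$ is the classical frequency shift \cite{LL}.)
We make the same change in the full equation, and put $\alpha=Be^{-i\omega_0\tau}$ and $\theta=\bar\alpha/\alpha$.
The lower bound in (\ref{boot}) allows us to divide by $\alpha$:
\begin{equation}\label{logeq}
\frac{\alpha_\tau}{\alpha}=\frac{i\omega_0}2\left[\zeta_*|\alpha|^2+\xi+\theta e^{-2i\omega_0\tau}\xi\right]+O(\tau^{-3/2}+\tau^{1/2}\ell^2).
\end{equation}
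In particular, $\alpha_\tau/\alpha$ and $\theta_\tau$ are $O(\ell+1/\tau)$.
By (\ref{local}), the functions $\theta_\tau$, $\xi$ and $q^2$ are $O(\mu)$ in $L^2(I)$, and the remainder in (\ref{logeq}) integrates to $O(\epsilon)$ over $I$.

We need (\ref{out}) with $\beta$ replaced by $1$ or $\theta$ on the whole of $I$.
Let $\beta_0$ be an admissible cutoff that equals $1$ on $[T+3\lambda,T'-3\lambda]$; if $|I|<7\lambda$, take $\beta_0=0$.
Let $\theta_\lambda$ be the convolution of $\theta$ with a mollifier of radius $\lambda$.
Since $|\theta|=1$, the product $\beta_0\theta_\lambda$ is admissible too.

Inserting $\beta_0$ changes the integrals by $O(\lambda^{1/2}\mu)=O(\epsilon^{1/3})$.
The function $\beta_0(\theta-\theta_\lambda)$ is $O(\lambda\mu)$ in $L^2(I)$, so replacing $\theta$ by $\theta_\lambda$ changes them by $O(\lambda\mu^2)=O(\epsilon^{2/3})$.
Consequently,
\[
\int_I\left(1+\theta e^{-2i\omega_0\tau}\right)\xi\,d\tau=\int_I\left(\zeta_0+\zeta_2\theta e^{-2i\omega_0\tau}\right)q^2\,d\tau+O(\epsilon^{1/3}+\delta).
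\]
Here $q^2=\alpha^2e^{2i\omega_0\tau}+2|\alpha|^2+\bar\alpha^2e^{-2i\omega_0\tau}+O(\tau^{-3/2})$.
One integration by parts shows that the oscillating terms give $O(T^{-1/2})=O(\epsilon)$.
The other terms give $(2\zeta_0+\zeta_2)\int_I|\alpha|^2d\tau$.
The coefficients add up to the constant of (\ref{amp}):
\[
\zeta_*+2\zeta_0+\zeta_2=\gamma_3-\tfrac{10}{27}\gamma^2+\ip{g}{2f_0+f_1}+\left(\tfrac23-\tfrac19\right)\tfrac23\gamma^2=\zeta .
\]

We now split $[t_0,\tau]$ into $O(|\ln\epsilon|)$ dyadic intervals and integrate (\ref{logeq}) over each.
The values of $\delta$ form a geometric progression, and so
\begin{equation}\label{int}
\ln\frac{\alpha(\tau)}{\alpha(t_0)}=\frac{i\omega_0\zeta}2M(\tau)+O(\Delta),\qquad
M=\int_{t_0}^\tau|\alpha|^2d\tau',\quad \Delta=\epsilon^{1/3}|\ln\epsilon|+\delta(\tau).
\end{equation}
With $\Gamma=\omega_0\zeta_I$, the real part of (\ref{int}) reads $(e^{\Gamma M})_\tau=\Gamma|\alpha(t_0)|^2(1+O(\Delta))$.
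As $\Delta$ is small and increasing, this integrates to
\[
\Gamma M=\ln\left[1+\Gamma|\alpha(t_0)|^2(\tau-t_0)\right]+O(\Delta).
\]
Substituting back in (\ref{int}), we obtain
\begin{equation}\label{fin}
\alpha(\tau)=\alpha(t_0)\left[1+\Gamma|\alpha(t_0)|^2(\tau-t_0)\right]^{i\zeta/(2\zeta_I)}\bigl(1+O(\Delta)\bigr).
\end{equation}

By (\ref{ab}) and the definition of $B$, the quantities $a$, $be^{-i\omega_0\tau}$ and $\alpha$ agree up to a factor $1+O(\epsilon)$.
Hence (\ref{fin}) holds with $a$ in place of $\alpha$ on both sides.
It shows that, up to a factor $1+O(\Delta)$, the product $\tau|b|^2$ lies between $t_0|a(t_0)|^2$ and $1/\Gamma$.
These two positive numbers are independent of $\epsilon$.
We take $C_0$ larger than twice each of them and twice each of their reciprocals.
The first pair of inequalities in (\ref{boot}) is then strict for small $c$ and $\epsilon_0$.

The other two were shown to be strict in section \ref{far}.
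By continuity, (\ref{boot}) and (\ref{fin}) hold up to $\tau=t_0+c\epsilon^{-6}$.
On the original clock $\Delta=O\bigl((\epsilon+\epsilon^6t)^{1/4}\bigr)$, and (\ref{fin}) is the inequality (\ref{main}).
This completes the proof of the theorem.

\section{Concluding remarks}\label{remarks}

The amplitude equation of \cite{BO,B}, derived formally for $t\sim\epsilon^{-2}$, has been proved to hold up to $t\sim\epsilon^{-6}$.
Over this interval the amplitude drops from $\epsilon$ to a value of order $\epsilon^3$; the estimates of \cite{DM} end before it reaches $\epsilon^2$.
Our estimate is two-sided, and it includes the logarithmic drift of the phase.
In the window $\epsilon^{-2}\ll t\ll\epsilon^{-6}$, the modulus forgets the initial condition:
\[
|a(t)|^2=\frac{\sinh^2(\sqrt2\,\pi)}{6\sqrt6\,\pi^2\,t}\,\bigl(1+o(1)\bigr).
\]

The proof passes the time $\epsilon^{-4}$ because it never approximates the radiation by a linear wave.
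It needs only the bound (\ref{Kfin}), which allows the wave trains to retain their amplitude $\epsilon^2$ to the end.
For the same reason, it says less about the far field than \cite{DM} does on the shorter interval.

The exponent $6$ reflects a balance of energies.
The self-interaction energy of a train with amplitude $\epsilon^2$ and length $\epsilon^{-2}$ is of order $\epsilon^6$, while the energy left in the mode is of order $1/t$.
Our estimates work as long as the former is the smaller.
We do not claim that the decay law fails afterwards.
Its validity for all times, and for perturbations that are not odd, is not settled here.

\section{Epilogue}

As recounted in \cite{B}, the wobbling kink turned up during a search for traces of integrability in the $\phi^4$ model.
Its fading is one of the clearest signs that the model is not integrable.
Yet a trace does survive, in the identity (\ref{current}), and it is this trace that lets us follow the fading for so long.

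\end{document}
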